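\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\kk}{\mathbf k}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
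\newcommand{\Res}{\operatorname*{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\title[Periods twisted by $\GL_4$]
{Uniqueness and central values for periods on $\GL_{2n}$ twisted by $\GL_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 11F67, 11F70}
\keywords{Linear periods, Speh representations, multiplicity one,
root numbers, central $L$-values}

\begin{document}
\begin{abstract}
Let $\pi$ and $\sigma$ be cuspidal representations of $\GL_{2n}$ and
$\GL_4$ over a number field. We pair $\pi$ with the Shalika coefficient
of a Speh representation built from $\sigma$. We prove an exact formula
relating the square of this period to $L(\frac12,\pi\times\wedge^2\sigma)$,
and a necessary and sufficient condition for its nonvanishing. At finite
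places we prove that every irreducible representation has at most one such
period, and we determine by root numbers which generic representations
have one.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}
Let $F$ be a local field of characteristic zero, with absolute value $\nu$
and a nontrivial additive character $\psi$. Put $G_r=\GL_r(F)$, and view
characters of $F^\times$ as characters of $G_r$ through the determinant.
Fix an irreducible unitary generic representation $\sigma$ of $G_4$, with
central character $\omega$ and exponents $e_1\geq\dots\geq e_4$, such that
\begin{equation}\label{eq:exp}
 e_1+e_2<\tfrac12.
\end{equation}
This holds if $\sigma$ is tempered. It also holds for every local component
of a unitary cuspidal representation, since the exterior square lift is an
isobaric sum of unitary cuspidal representations (see \cite{Kim,He2}).

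Let $A_n$ be the Speh representation of $G_{4n}$ attached to $\sigma$,
that is, the irreducible quotient of
$\sigma\nu^{(n-1)/2}\times\dots\times\sigma\nu^{(1-n)/2}$. Set
\[
 U=\left\{u=\begin{pmatrix}1&x\\0&1\end{pmatrix}:x\in\Mat_{2n}\right\},
 \qquad\psi(u)=\psi(\tr x),\qquad\iota(g)=\diag(g,g)\quad(g\in G_{2n}).
\]
A \emph{$\sigma$-twisted period} on a representation $\pi$ of $G_{2n}$ is
a bilinear form $\ell$ on $\pi\times A_n$ with
\[
 \ell(gv,u\iota(g)a)=\psi(u)\ell(v,a)\qquad(g\in G_{2n},\ u\in U).
\]
Write $\Per(\pi)$ for the space of these forms, and put
$\pi^*=\pi^\vee\otimes\omega^{-1}$. Call an essentially square-integrable
representation $\delta$ \emph{symplectic} if its parameter is symplectic
with similitude character $\omega^{-1}$. Call it \emph{positive} if it is
symplectic and
\[
 \varepsilon(\tfrac12,\delta\times\wedge^2\sigma,\psi)=\omega_\delta(-1),
\]
where $\omega_\delta$ is its central character.

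\begin{theorem}\label{thm:local}
Let $F$ be non-Archimedean.
\begin{enumerate}
\item One has $\dim\Per(\pi)\leq1$ for every irreducible representation
$\pi$ of $G_{2n}$, and for every standard module.
\item Suppose that $\sigma$ is a local component of a cuspidal
representation. Let $\pi=\delta_1\times\dots\times\delta_r$ be irreducible,
with each $\delta_i$ essentially square-integrable. Then $\Per(\pi)\ne0$
if and only if there is an involution $w$ of $\{1,\dots,r\}$ such that
$\delta_{w(i)}\simeq\delta_i^*$ for all $i$ and $\delta_i$ is positive
whenever $w(i)=i$.
\end{enumerate}
\end{theorem}

Now let $\kk$ be a number field with adele ring $\A$, and write
$[G]=G(\kk)\backslash G(\A)$. Let $\sigma$ and $\pi$ be unitary cuspidal
representations of $\GL_4(\A)$ and $\GL_{2n}(\A)$ with
$\omega_\pi\omega^n=1$. Let $\cE_n$ be the representation in the discrete
spectrum of $\GL_{4n}$ whose local components are the $A_n$. Define
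\begin{equation}\label{eq:period}
 \cP(\varphi,\phi)=\int_{[\PGL_{2n}]}\varphi(g)\phi^\psi(g)\,dg,\qquad
 \phi^\psi(g)=\int_{[U]}\phi(u\iota(g))\psi^{-1}(u)\,du
\end{equation}
for $\varphi\in\pi$ and $\phi\in\cE_n$. All $L$-functions below are complete.

\begin{theorem}\label{thm:global}
The period $\cP$ is nonzero on $\pi\times\cE_n$ if and only if the following
three conditions hold:
\begin{enumerate}
\item $L(s,\pi,\wedge^2\otimes\omega)$ has a pole at $s=1$;
\item $L(\frac12,\pi\times\wedge^2\sigma)\ne0$;
\item at each place $v$, every symplectic factor of
$\pi_v=\delta_1\times\dots\times\delta_r$ is positive.
\end{enumerate}
\end{theorem}

Condition (3) holds automatically wherever $\pi_v$ or $\sigma_v$ is a
principal series.

Uniqueness of linear periods is due to Jacquet--Rallis \cite{JR}.
Chen--Sun \cite{CS} allowed twists by most characters, and Li--Lu--Xiao
\cite{LLX}, whose paper was our starting point, allowed all characters.
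Globally, the linear period twisted by a character $\eta$ detects
symplectic type together with the value $L(\frac12,\pi\otimes\eta)$
(see \cite{FJ}). For trivial similitude character, that value is up to sign
a square root of the central value of $\pi$ twisted by the split orthogonal
parameter $\eta\oplus\eta^{-1}$. Here this parameter is replaced by the
six-dimensional orthogonal parameter $\wedge^2\sigma$, which is in general
irreducible.

For $n=1$, the period \eqref{eq:period} is the generalized Shalika period
on $\GL_4\times\GL_2$. It is a Bessel period in the sense of \cite{GGP},
and Prasad \cite{Pr} studied it locally. In that case the period is known
to vanish when the central value does (see the introduction of \cite{CG}).
Cauchi--Gutierrez Terradillos proved the converse for representations
unramified at all places (see \cite[Theorem~A]{CG}).
Theorem~\ref{thm:global} has no restriction on $n$, on $\kk$, or on the
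ramification. We know of no earlier work on \eqref{eq:period} for $n\geq2$.

Theorem~\ref{thm:global} comes from an exact formula. Put $m=2n$. Let
$\lambda=\prod_v\lambda_v$ be the Fourier coefficient on $\cE_m$ along the
unipotent radical of type $(m,m,m,m)$, for the character
$\psi(\tr(x_{12}+x_{23}+x_{34}))$. Factor the pairing
$\langle\varphi,\varphi'\rangle=\int_{[\PGL_m]}\varphi\varphi'\omega$ on
$\pi\times\pi^*$ into local pairings. With $d(h)=\diag(h,h,1_m,1_m)$, set
\begin{align}
 Z_v(s)&=\int_{\GL_m(\kk_v)}\langle h\varphi_v,\varphi'_v\rangle\,
 \lambda_v(d(h)\phi_v)\,|\det h|^{s-3m/2}\,dh,\label{eq:Z}\\
 \cL(s,\pi_v)&=\frac{L(\frac12+s,\pi_v\times\wedge^2\sigma_v)\,
 L(2s,\pi_v,\wedge^2\otimes\omega_v)}{L(1+2s,\pi_v,\Sym^2\otimes\omega_v)}.
 \label{eq:L}
\end{align}
Use one Haar measure on $\GL_m(\A)$ throughout. Give compact unipotent
quotients volume one, and give $\kk^\times\backslash\A^\times$ the measure
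whose image under $|\cdot|$ is $dt/t$.

\begin{theorem}\label{thm:formula}
The quotient $Z_v(s)/\cL(s,\pi_v)$ is holomorphic at $s=0$. Its value
$Z_v^\natural$ is $1$ for unramified data. It is not identically zero if
and only if condition (3) holds at $v$. Suppose that (1) holds, so that
$\pi^*=\pi$. Let $\varphi,\varphi'\in\pi$ and $\phi\in\cE_{2n}$ be
factorizable automorphic forms, and write the constant term of $\phi$ on
$\GL_{4n}\times\GL_{4n}$ as
$|\det g_1/\det g_2|^{3n/2}\sum_i\phi_i(g_1)\phi'_i(g_2)$, with
$\phi_i,\phi_i'\in\cE_n$. Then
\[
 \sum_i\cP(\varphi,\phi_i)\cP(\varphi',\phi_i')
 =-\frac n2\,L(\tfrac12,\pi\times\wedge^2\sigma)\,
 \frac{\Res_{s=0}L(s,\pi,\wedge^2\otimes\omega)}{L(1,\pi,\Sym^2\otimes\omega)}
 \prod_vZ_v^\natural.
\]
\end{theorem}

The proof of uniqueness uses no anti-involution. The Jacquet modules of
$(A_n)_{U,\psi}$ have a filtration with only two relevant terms, one open
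and one closed. We apply it to an infinitesimal deformation of a standard
module over the coinvariant algebra of a symmetric group, and compare
dimensions. The same two terms appear in the integral of a truncated
Eisenstein series on $\GL_{4n}$. There the open term is Eulerian, and its
residue at $s=0$ is a multiple of the closed term $\cP\otimes\cP$.

Several ideas are taken from earlier work. The ordering of segments in
Section~\ref{sec:unique} is that of Matringe \cite{Mat}. The global
strategy is the method of intertwining periods of Jacquet--Lapid--Rogawski
\cite{JLR}, as developed for symmetric pairs by Matringe--Offen--Yang
\cite{MOY}. Integrals of the shape \eqref{eq:Z} were studied for
metaplectic theta representations by Kaplan--M\"ollers \cite{KM}.

Section~\ref{sec:prelim} collects the facts we quote and two forms of root
exchange. Section~\ref{sec:filtration} constructs the filtration, and
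Section~\ref{sec:unique} proves uniqueness. Section~\ref{sec:zeta} shows
that the local integrals are multiplicative. Section~\ref{sec:unfold}
contains the global computation and the functional equation.
Section~\ref{sec:poles} locates the local poles and completes the proofs.

\section{Notation and preliminaries}\label{sec:prelim}
Over an Archimedean field, representations are Casselman--Wallach,
functionals are continuous, and tensor products are completed. The symbols
$\times$ and $r_{k,l}$ denote normalized induction and the normalized
Jacquet functor, and $\Delta_P$ is the modulus character of $P$. A
character $\chi$ of $F^\times$ has \emph{exponent} $e$ if $|\chi|=\nu^e$.
Local factors are Artin factors of Langlands parameters.

For blocks $\alpha,\beta$ of a direct sum decomposition, put
$E_{\alpha\beta}=1+\Hom(\beta,\alpha)$. Let $\cV=\bigoplus\cV_i$ be a graded
space and $f$ an endomorphism of degree one. We attach to them the group
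$V$ of matrices $1+x$ with $x$ lowering the degree, and the character
$\psi_f(1+x)=\psi(\tr fx)$. We speak of \emph{type $(4,m)$} when
$\cV_1=\dots=\cV_4=F^m$ and $f$ is the shift.

\subsection{Speh representations}
The representation $A_m$ has a unique functional $\lambda=\lambda_m$ of
type $(4,m)$, up to a scalar (see \cite[Theorem~4]{CFGK}). Let
$m=m_1+m_2$, and split $\cV_i=p_i\oplus q_i$ accordingly. The embedding
$A_m\subset A_{m_1}\nu^{-m_2/2}\times A_{m_2}\nu^{m_1/2}$, taken for the
stabilizer of $\bigoplus p_i$, gives a surjection
$\ev:A_m\to A_{m_1}\otimes A_{m_2}$. With
$\lambda^0=(\lambda_{m_1}\otimes\lambda_{m_2})\circ\ev$ and a suitable
Haar measure,
\begin{equation}\label{eq:lambda}
 \lambda(a)=\int_{\cY}\lambda^0(ya)\,dy,\qquad\cY=\prod_{i<j}E_{q_ip_j},
\end{equation}
up to a nonzero scalar (see \cite[Lemma~9]{CFGK}). By uniqueness and
induction on $m$, the diagonal $G_m$ acts on $\lambda$ by $\omega$.

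For $e_1+e_2<\eta<\frac12$ and any $N$, the Whittaker functions of $\sigma$
satisfy
\begin{equation}\label{eq:Whit}
 |W(\diag(t,t,1,1))|\ll_W|t|^{2-\eta}(1+|t|)^{-N}.
\end{equation}
In the Archimedean case the constant is a continuous seminorm of $W$
(see \cite[\S15.2]{Wal}).

In the rest of this subsection $F$ is non-Archimedean. If an irreducible
representation has nonzero $(V,\psi_f)$-coinvariants, the Jordan type of
$f$ is dominated by the transpose of the partition given by the lengths of
its Zelevinsky segments. Here a segment on a cuspidal representation of
$G_d$ is counted $d$ times (see \cite[I.16, II.2]{MW1} and \cite{Var}).
In particular,
\begin{equation}\label{eq:depth}
 (A_n)_{V,\psi_f}=0\qquad\text{if }f^4\ne0.
\end{equation}

\begin{lemma}\label{lem:speh}
On the unnormalized Jacquet module of $A_n$ for $G_{2c}\times G_{4n-2c}$,
the center of $G_{2c}$ has exponents at least $\frac32c(2n-c)$. The summand
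where equality holds is zero if $c$ is odd. If $c=2n'$ and $n''=n-n'$, it is
\[
 A_{n'}\nu^{3n''/2}\boxtimes A_{n''}\nu^{-3n'/2},
\]
and the other summands have no coinvariants of type $(4,n')$ on the first
factor.
\end{lemma}
\begin{proof}
Write the cuspidal support of $\sigma$ as $\rho_i\nu^{c_i+e_i}$,
$1\le i\le4$. Here $\rho_i$ is unitary, $c_i$ is the position in a centered
segment, and a cuspidal representation of $G_d$ is listed $d$ times. By
\cite[Theorem~2.1]{KL} and the geometric lemma, the Jacquet module is
filtered by pieces indexed by distinct integer vectors $(n_1,\dots,n_4)$
of sum $2c$. Within a segment of $\sigma$, the integer $n_i$ is a
nondecreasing function of $c_i$. The first factor of the piece is a
subquotient of the product of the Zelevinsky segment representations that
start at $\rho_i\nu^{c_i+e_i-(n-1)/2}$ and have length $n_i$.

Put $x_i=n_i-c/2$. The unnormalized central exponent of the piece is
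\[
 \tfrac32c(2n-c)+\sum_i c_ix_i+\sum_i(\tfrac12x_i^2+e_ix_i).
\]
The first sum is nonnegative by monotonicity. In the integer coordinates
$u_j=x_1+x_j$, the second is $\sum_{j=2}^4(\frac12u_j^2+(e_1+e_j)u_j)$.
Unitarity and \eqref{eq:exp} give $|e_1+e_j|<\frac12$, so this is positive
unless $x=0$. The piece with $x=0$ is the displayed one. For any other
piece, the transpose of $(n_1,\dots,n_4)$ does not dominate $(4^{n'})$.
\end{proof}

\subsection{Root exchange}
Let $C$ be a unipotent group with a character $\psi$. Let $X$ and $Y$ be
vector groups that meet $C$ trivially and normalize $(C,\psi)$. Suppose
that $[X,Y]\subset C$ and that $\psi([y,x])$ is a perfect pairing. Extend
$\psi$ trivially to $X$ and $Y$. A $(CX,\psi)$-equivariant functional
$\ell$ on a representation $A$ satisfies
\[
 \ell(yxa)=\psi([y,x])\ell(ya).
\]
Hence $y\mapsto\ell(ya)$ is a Schwartz function, and
$\ell^Y(a)=\int_Y\ell(ya)\,dy$ is $(CY,\psi)$-equivariant. The function
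$x\mapsto\ell^Y(xa)$ is its Fourier transform, so $\ell\mapsto\ell^Y$ is
injective. If $F$ is Archimedean and $|\ell|\le q$ for a continuous
seminorm $q$, differentiation along $X$ gives
$\int_Y|\ell(ya)|\,dy\leq q'(a)$, with $q'$ depending only on $q$. Thus
root exchange preserves uniform bounds, and it preserves the orders of
zeros and poles of meromorphic families.

If $F$ is non-Archimedean, one obtains
\begin{equation}\label{eq:exchange}
 A_{CY,\psi}\simeq A_{CX,\psi}\otimes|\det\operatorname{Ad}|_Y|,
\end{equation}
equivariantly for any group normalizing $C$, $\psi$, $X$ and $Y$
(see \cite[Lemma~2.2]{GRS}).

We shall apply this to a decomposition $\cV=\cV'\oplus\cV''$ into graded
$f$-stable subspaces. For $t\geq0$, let $V_t$ be the group attached to the
grading in which the degrees of $\cV'$ are lowered by $t$. With
$C_t=V_t\cap V_{t+1}$, we have $V_t=C_tY_t$ and $V_{t+1}=C_tX_t$, where
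\begin{equation}\label{eq:shift}
 X_t=1+\bigoplus_i\Hom(\cV''_i,\cV'_{i+t}),\qquad
 Y_t=1+\bigoplus_i\Hom(\cV'_{i+t+1},\cV''_i).
\end{equation}
Both groups normalize $(C_t,\psi_f)$. Their commutator pairing is
$\psi(\tr f[y,x])$ in additive coordinates; it may be degenerate.

The next lemma handles several exchanges at once. Let $I$ be a set of
indices for which $f_i:\cV_i\to\cV_{i+1}$ is invertible. Let $\cN_I$ be the
group of block lower unipotent matrices that agree with the identity
outside the block rows indexed by $I$.

\begin{lemma}\label{lem:decay}
If $\ell$ is $(V,\psi_f)$-equivariant, then $y\mapsto\ell(ya)$ is a
Schwartz function on $\cN_I$. If $F$ is Archimedean and $|\ell|\leq q$, then
\[
 |\ell(ya)|\leq q_N(a)\bigl(1+\max_{i\in I}\|f_i^{-1}\|\bigr)^{C_N}\|y\|^{-N},
\]
where the seminorm $q_N$ and the constant $C_N$ depend only on $q$ and $N$.
\end{lemma}
\begin{proof}
Let $\mathfrak q$ be the space of block upper triangular matrices. Choose
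$\xi$ of minimal norm in $y^{-1}(f+\mathfrak q)y$. Row $i+1$ of $y\xi$ is
$f_i$ times row $i$ of $y$, plus a combination of the later rows of $y$.
Since $y$ is lower unipotent, the coefficients of this combination can be
read off from the columns beyond $i$. By descending induction, the entries
of $y\in\cN_I$ are polynomials in the entries of $\xi$ and of the
$f_i^{-1}$, $i\in I$.

On the other hand, $\|\xi\|$ is the norm of the linear form that defines
the character of $y^{-1}Vy$ on $\ell\circ y$. If $F$ is non-Archimedean,
smoothness of $a$ gives $\ell(ya)=0$ for large $\|\xi\|$. If $F$ is
Archimedean, differentiation gives
$(1+\|\xi\|)^N|\ell(ya)|\le q'_N(a)\|y\|^{C}$, with $C$ independent of $N$.
The estimate follows, and derivatives are treated by changing $a$.
\end{proof}

\subsection{Intertwining operators and \texorpdfstring{$L$}{L}-functions}
\label{sec:facts}
Define $M(\pi_1,\pi_2):\pi_1\times\pi_2\to\pi_2\times\pi_1$ with the block
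permutation matrix and the self-dual measure. We use the following facts
(see \cite{Sh1,Sh2} and \cite[\S I]{MW2}).
\begin{enumerate}
\item[(M1)] As meromorphic families,
$M(\pi_2,\pi_1)M(\pi_1,\pi_2)
=\gamma(1,\pi_1\times\pi_2^\vee,\psi)/\gamma(0,\pi_1\times\pi_2^\vee,\psi)$.
\item[(M2)] If $\pi_1,\pi_2$ are irreducible and generic, with exponents in
$(-\frac12,\frac12)$, then
\[
 \frac{L(1+2s,\pi_1\times\pi_2^\vee)}{L(2s,\pi_1\times\pi_2^\vee)}
 M(\pi_1\nu^s,\pi_2\nu^{-s})
\]
is holomorphic and invertible at $s=0$.
\item[(M3)] If $\delta$ is square-integrable on $G_m$ and $m$ is even, then
$\gamma(2s,\delta\times\delta^\vee,\psi)M(\delta\nu^s,\delta\nu^{-s})$
is the identity at $s=0$.
\end{enumerate}

Globally, $L(s,\pi\times\wedge^2\sigma)$ is a product of Rankin--Selberg
$L$-functions of unitary cuspidal representations \cite{Kim,He2}. Hence it
satisfies the usual functional equation and is holomorphic at $\frac12$.
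The twisted exterior and symmetric square $L$-functions satisfy their
functional equations and have no zero at $s=1$ (see \cite{Sh3,Sh4}, and
\cite{Sh2,She} for the comparison with Artin factors). If
$\pi\simeq\pi^*$, their product has a simple pole at $s=1$, so exactly one
of them has a pole there.

\section{The rank filtration}\label{sec:filtration}
Let $k+l=2n$, and let $P=MN$ be the parabolic subgroup of type $(k,l)$ in
$G_{2n}$. Grade $F^{4n}$ so that the two copies of $F^k$ have degrees $1,2$
and the two copies of $F^l$ have degrees $3,4$. Then
$U=E_{12}E_{14}E_{32}E_{34}$, and $\iota(N)$ is the diagonal in
$E_{13}E_{24}$. Root exchange with
\begin{equation}\label{eq:first}
 C=E_{12}E_{14}E_{34}\,\iota(N),\qquad X=E_{13},\qquad Y=E_{32}
\end{equation}
relates $U\iota(N)=CY$ to $V'=CX$. We have $V=V'E_{23}$. The extensions of
$\psi$ from $V'$ to $V$ are the characters $\psi_\xi=\psi_f$ with
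$f=(1,\xi,1)$ and $\xi\in\Hom(F^k,F^l)$.

Assume in this section and the next that $F$ is non-Archimedean. Put
\[
 \Pi_n=(A_n)_{U,\psi},\qquad\Phi(\pi)=(\pi\otimes\Pi_n)_{G_{2n}}.
\]
The functor $\Phi$ is right exact, and $\Per(\pi)$ is the dual of
$\Phi(\pi)$. We let $\Phi$ be zero on groups of odd size and the identity
on $G_0$.

Fourier expansion along $E_{23}$ filters $(\Pi_n)_N$ by the rank $j$ of
$\xi$. Rank zero gives a quotient, and maximal rank gives a submodule.
Put $c=k-j$ and $c'=l-j$. The stabilizer of a standard $\xi$ of rank $j$ is
\[
 M_j=(G_c\times G_j\times G_{c'})\ltimes(N_{c,j}\times N_{j,c'}),
\]
where $N_{c,j}\subset G_k$ and $N_{j,c'}\subset G_l$ are the standard
unipotent radicals. The piece of rank $j$ is the unnormalized compact
induction from $M_j$ to $M$ of
$(A_n)_{V,\psi_\xi}\otimes|\det\operatorname{Ad}|_Y|$.

The operator $f$ has $c$ Jordan chains in degrees $1,2$, has $j$ chains in
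degrees $1,\dots,4$, and has $c'$ chains in degrees $3,4$. Let $\cV'$ be
the span of the first family if $c>0$, and of the second if $c=0$. Let
$\cV''$ be the span of the remaining chains.

\begin{lemma}\label{lem:separate}
In the notation of \eqref{eq:shift},
\[
 (A_n)_{V,\psi_f}\simeq(A_n)_{V_4,\psi_f}\otimes|\det\operatorname{Ad}|_{Y_0}|
\]
as modules for $G_c\times G_j\times G_{c'}$. If $c>0$, then
$Y_0\simeq\Hom(F^c,F^j)$ and $N_{c,j}$ acts trivially. If $c=0$, then
$Y_0\simeq\Hom(F^j,F^{c'})$ and $N_{j,c'}$ acts trivially.
\end{lemma}
\begin{proof}
The kernels of the pairing between $X_t$ and $Y_t$ consist of the maps that
commute with $f$. An element of the kernel in $Y_t$ kills $\cV_1'$ for
reasons of degree. As $\cV'_1$ generates $\cV'$, that kernel is zero. Let
$R_t$ be the kernel in $X_t$, and choose a complement $X_t'$ stable under
$G_c\times G_j\times G_{c'}$. By \eqref{eq:exchange}, we may pass from
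$V_t$ to $C_tX_t'$, and this commutes with the action of $R_t$.

We claim that $R_t$ acts trivially. Its coinvariants for a nontrivial
character are $(A_n)_{V_{t+1},\psi_{f+\zeta}}$, where
$\zeta\in\bigoplus_i\Hom(\cV'_{i+t},\cV''_i)$ is not orthogonal to $R_t$.
In particular $\zeta$ is not of the form $[y,f]$ with $1+y\in Y_t$. Let
$b\in\{2,4\}$ be the length of the chains in $\cV'$. If $(f+\zeta)^b$
killed $\cV'_1$, the formula $(1+y)f^iv=(f+\zeta)^iv$, for $v\in\cV_1'$,
would define such a $y$. So $(f+\zeta)^b\cV'_1$ is a nonzero subspace of
$\cV''_{b-t}$. When $b=2$, the map $f^2$ is injective on $\cV''_1$ and
$\cV''_2$. In both cases $(f+\zeta)^4\ne0$, and \eqref{eq:depth} proves
the claim.

We can therefore pass from $V_t$ to $V_{t+1}$ for each $t$. Inspection of
the degrees shows that $Y_t$ is trivial for $t\geq1$, and that $Y_0$ and
$R_0$ are the groups in the statement.
\end{proof}

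Let $R$ be a finite-dimensional commutative local $\C$-algebra. For $s$ in
its maximal ideal, $\nu^s=\exp(s\log\nu)$ is a character with values in
$R^\times$.

\begin{proposition}\label{prop:sequence}
Let $\delta$ be an essentially square-integrable representation of $G_k$
with nonnegative central exponent, and let $\tau$ be a smooth
$R[G_l]$-module. There is an exact sequence of $R$-modules
\[
 \Phi\bigl((\delta\nu^s\omega\otimes_Rr_{k,l-k}\tau)_{G_k}\bigr)
 \longrightarrow\Phi(\delta\nu^s\times\tau)
 \longrightarrow\Phi(\delta)\otimes\Phi(\tau/s\tau)\longrightarrow0.
\]
The first term comes from rank $k$, and is zero if $k>l$.
\end{proposition}
\begin{proof}
The middle term is the space of $M$-coinvariants of
$(\delta\nu^s\boxtimes\tau)\otimes\Delta_P^{-1/2}(\Pi_n)_N$. The piece of
rank $j$ contributes the $M_j$-coinvariants of
\[
 (\delta\nu^s\boxtimes\tau)\otimes(A_n)_{V,\psi_\xi}\otimes
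 \Delta_P^{-1/2}\Delta_{M_j}^{-1}|\det\operatorname{Ad}|_Y|.
\]

Suppose $c>0$. By Lemma~\ref{lem:separate}, we may replace $\delta$ by its
Jacquet module along $N_{c,j}$. Also $(A_n)_{V_4,\psi_f}$ is a quotient of
the Jacquet module in Lemma~\ref{lem:speh}. The exponents of the center of
$G_c$ are therefore
\[
 (\epsilon_1+\tfrac12cj)+\bigl(\epsilon_2+\tfrac32c(j+l)-cj\bigr)
 -\tfrac12cl-cj-cl=\epsilon_1+\epsilon_2.
\]
Here $\epsilon_1$ is the exponent on $r_{c,j}(\delta)$, and
$\epsilon_2\geq0$ is the excess in Lemma~\ref{lem:speh}. We have
$\epsilon_1\geq0$, with strict inequality if $j>0$. So only $j=0$ and
$\epsilon_2=0$ can contribute. That summand of the rank zero piece is
$\Delta_P^{1/2}(\Pi_{k/2}\boxtimes\Pi_{l/2})$, and it is zero for odd $k$.
The center of $G_k$ forces $s$ to act by zero on the coinvariants. This
gives the third term.

Suppose $c=0$, and put $\vartheta(g,g')=\nu(g)^{c'}\nu(g')^{-k}$ on
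$G_k\times G_{c'}$. Lemma~\ref{lem:speh} identifies $(A_n)_{V_4,\psi_f}$
with $\vartheta^3(\omega\boxtimes\Pi_{n-k})$. The two root exchanges
contribute $\vartheta^{-2}$, and $\Delta_P^{-1/2}\Delta_{M_j}^{-1}$
contributes $\vartheta^{-3/2}$. Normalizing the Jacquet module of $\tau$
contributes $\vartheta^{1/2}$. These characters cancel, which gives the
first term.
\end{proof}

\section{Uniqueness on standard modules}\label{sec:unique}
Let $R_h$ be the quotient of $\C[s_1,\dots,s_h]$ by the symmetric
polynomials without constant term. The monomials $\prod s_i^{a_i}$ with
$a_i\leq h-i$ form a basis, and $s_1^h=0$. Consequently
\begin{equation}\label{eq:dims}
 \dim R_h=h!,\qquad\dim R_h/(s_i)=(h-1)!,\qquad
 \dim R_h/(s_i+s_j)\leq h\,(h-2)!\quad(i\ne j).
\end{equation}

\begin{lemma}\label{lem:free}
For essentially square-integrable $\delta$, there is an $R_h$-linear
isomorphism of representations
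$\delta\nu^{s_1}\times\dots\times\delta\nu^{s_h}\simeq
R_h\otimes(\delta\times\dots\times\delta)$.
\end{lemma}
\begin{proof}
Write $I_R$ for the left side and $I$ for its reduction modulo the maximal
ideal. The normalized intertwining operators are holomorphic at the origin
and satisfy the cocycle relation. They define a semilinear action of
$\mathfrak S_h$ on $I_R$. As $I$ is irreducible, $\mathfrak S_h$ acts on it
by a character, which we may assume trivial after a twist. The graded
module of $I_R$ is then $R_h\otimes I$, with $\mathfrak S_h$ acting on the
first factor. Since $R_h^{\mathfrak S_h}=\C$, the invariants of $I_R$ map
isomorphically onto $I$. They generate the free module $I_R$ freely.
\end{proof}

\begin{lemma}\label{lem:discrete}
For essentially square-integrable $\delta$, one has $\dim\Phi(\delta)\le1$.
Moreover $\Phi(\delta)=0$ unless $\delta\simeq\delta^*$.
\end{lemma}
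\begin{proof}
By the central character we may assume that $\delta$ is unitary. Take
$R=R_2=\C[s]/(s^2)$. By Lemma~\ref{lem:free}, the module
$\Psi=\Phi(\delta\nu^s\times\delta\nu^{-s})$ is free over $R$.
Proposition~\ref{prop:sequence} gives a submodule $\Psi_0$ whose quotient
$\Phi(\delta)^{\otimes2}$ is killed by $s$. The module $\Psi_0$ is cyclic,
and it is zero unless $\delta\simeq\delta^*$. Now $s\Psi$ lies in $\Psi_0$
and is killed by $s$. So its dimension is at most one, and it vanishes
unless $\delta\simeq\delta^*$. Finally $s\Psi\simeq\Psi/s\Psi$ maps onto
$\Phi(\delta)^{\otimes2}$.
\end{proof}

\begin{proposition}\label{prop:standard}
Every standard module $S=\delta_1\times\dots\times\delta_r$ satisfies
$\dim\Phi(S)\le1$. If $\Phi(S)\ne0$, there is an involution $w$ with
$\delta_{w(i)}\simeq\delta_i^*$ for all $i$ and $\Phi(\delta_i)\ne0$
whenever $w(i)=i$.
\end{proposition}
\begin{proof}
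We use induction on $r$. Let $\alpha_i\leq\beta_i$ be the least and greatest
twists of a unitary cuspidal representation in the segment of $\delta_i$.
Transpose-inverse replaces $\sigma$ and the $\delta_i$ by their
contragredients, so we may assume $\max\beta_i\geq-\min\alpha_i$. Permuting
unlinked factors, we arrange that $\beta_1\geq\dots\geq\beta_r$ and that
equal factors are adjacent. Then $\delta_1$ has nonnegative exponent.

\emph{Step 1: a recursive bound.}
Apply Proposition~\ref{prop:sequence} to a deformation
$S_R=\delta_1\nu^{s_1}\times\dots\times\delta_r\nu^{s_r}$. The Jacquet
module of $\delta_2\times\dots\times\delta_r$ is filtered by pieces whose
first factor is a product of upper parts of the segments. This product is
again a standard module. It has the quotient $\delta_1^*$ only if it has a
single factor, isomorphic to $\delta_1^*$. The segment of $\delta_1^*$
begins at $-\beta_1\le\min\alpha_i$, so this factor is a whole $\delta_i$.
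The $G_k$-coinvariants are then $R/(s_1+s_i)$. Writing superscripts for
omitted factors, we get from right exactness
\begin{equation}\label{eq:recursion}
\begin{split}
 \dim\Phi(S_R)\le{}&\dim\Phi(\delta_1)\cdot\dim R/(s_1)\cdot\dim\Phi(S^{1})\\
 &+\sum_{i>1,\ \delta_i\simeq\delta_1^*}\dim R/(s_1+s_i)\cdot\dim\Phi(S^{1,i}).
\end{split}
\end{equation}
With $R=\C$ and Lemma~\ref{lem:discrete}, this proves the second assertion.

\emph{Step 2: choice of the deformation.}
Let $h$ be the number of factors isomorphic to $\delta_1^*$. If $h=0$, then
$\Phi(S)=0$. Otherwise take $R=R_h$, and deform exactly these $h$ factors.
By Lemma~\ref{lem:free}, the left side of \eqref{eq:recursion} is
$h!\dim\Phi(S)$. We bound the right side by \eqref{eq:dims},
Lemma~\ref{lem:discrete} and the induction hypothesis.

If $\delta_1\not\simeq\delta_1^*$, the right side is at most
$h\,(h-1)!=h!$. If $\delta_1\simeq\delta_1^*$ and $h=1$, it is at most $1$.
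If $\delta_1\simeq\delta_1^*$ and $h\geq2$, it is at most
\[
 (h-1)!+(h-1)h\,(h-2)!=h!\,(1+1/h)<2\,h!.
\]
In each case the integer $\dim\Phi(S)$ is at most one.
\end{proof}

Every irreducible representation is a quotient of a standard module, so
Theorem~\ref{thm:local}(1) follows.

\section{Multiplicativity of the local integrals}\label{sec:zeta}
From now on $F$ is arbitrary, $\sigma$ is a local component of a cuspidal
representation, and $m\geq1$ may be odd. We use the notation of
\eqref{eq:first} with $k=l=m$.

\subsection{The integrals}
For a representation $\pi$ of $G_m$ of finite length, define
$Z(s;v\otimes v',a)$ on $\pi\otimes\pi^*\otimes A_m$ by \eqref{eq:Z}. The
function $\lambda(ga)$ has moderate growth, being a local factor of a
Fourier coefficient. An element $1+z\in E_{23}$ multiplies
$\lambda(d(h)a)$ by $\psi(\tr hz)$. Hence, for some $C$ and all $N$,
\begin{equation}\label{eq:gauge}
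 |\lambda(d(h)a)|\ll_a|\det h|^{-C}(1+\|h\|)^{-N},
\end{equation}
where $\|\cdot\|$ is a norm on $\Mat_m$. So $Z$ converges absolutely for
$\Re s\gg0$.

Put $\mu=\lambda^Y$. This functional is $(U,\psi)$-equivariant and
$\iota(N)$-invariant, and the diagonal subgroup $G_m\subset M$ acts on it
by $\omega$. For $f\in\pi\nu^s\times\pi^*\nu^{-s}$, set
\begin{equation}\label{eq:J}
 J_\pi(s;f,a)=\int_{G_mN\backslash G_{2m}}\langle f(g)\rangle\,\mu(\iota(g)a)\,dg
 =\int_KZ^Y(s;f(k),\iota(k)a)\,dk.
\end{equation}
Here $\langle\cdot\rangle$ is the pairing on $\pi\otimes\pi^*$, and $K$ is
the standard maximal compact subgroup. This is a $\sigma$-twisted period.
Root exchange and Frobenius reciprocity are injective, so $Z$ and $J_\pi$
have the same zeros and poles as families of functionals.

\subsection{Induction of periods}
Let $m=m_1+m_2$. Write $F^{2m}=p\oplus q\oplus\bar p\oplus\bar q$, with
blocks of sizes $m_1,m_2,m_1,m_2$. Under $\iota$, the block $p$ corresponds
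to $p_1,p_2$ and $\bar p$ corresponds to $p_3,p_4$; likewise for $q$. Let
$Q$ be the stabilizer of $p\oplus\bar p$.

For a functional $\ell$ on $A_{m_1}\otimes A_{m_2}$ that is
$(U,\psi)$-equivariant in each variable, put
\[
 \ell^\flat(a)=\int_{Y_Q}\ell(\ev(ya))\,dy,\qquad
 Y_Q=E_{q_1p_2}E_{q_1p_4}E_{q_3p_2}E_{q_3p_4}.
\]
This is the root exchange \eqref{eq:first} for $Q$. Thus $\ell^\flat$ is
$(U,\psi)$-equivariant and invariant under the unipotent radical of $Q$.
The injective map $\ell\mapsto\ell^\flat$ twists the action of the Levi
subgroup by $\Delta_Q^{1/2}$. Periods $\ell_i\in\Per(\tau_i)$ therefore give
a period on $\tau_1\times\tau_2$, namely
\[
 (\ell_1\star\ell_2)(f,a)=\int_{Q\backslash G_{2m}}
 (\ell_1\otimes\ell_2)^\flat(f(g),\iota(g)a)\,dg.
\]
It is nonzero if $\ell_1$ and $\ell_2$ are nonzero. Set
$\mu^0=(\mu_{m_1}\otimes\mu_{m_2})^\flat$.

\begin{lemma}\label{lem:fourier}
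There is a constant $C\ne0$ such that
\[
 \int_{E_{pq}}\mu(\iota(x)a)\,dx=C\int_{E_{q\bar p}}\mu^0(\iota(y)a)\,dy.
\]
Both integrals converge absolutely.
\end{lemma}
\begin{proof}
Order the blocks as $p_1,\dots,p_4,q_1,\dots,q_4$. Let $\cN$ be the group of
block lower unipotent matrices with trivial rows $p_4$ and $q_4$. By
Lemma~\ref{lem:decay}, $\lambda^0(ya)$ is a Schwartz function on $\cN$. The
right side is its integral over the subgroup
\[
 \mathcal G=E_{p_3p_2}E_{q_3q_2}\,Y_Q\,\iota(E_{q\bar p})
 =(U\cap\cN)\rtimes\iota(E_{q\bar p}).
\]

On the left, $\iota(E_{pq})$ normalizes $Y=E_{32}$. The double integral
converges absolutely by \eqref{eq:gauge} and root exchange. So the left side
is $\int_Y\lambda'(ya)\,dy$, where
$\lambda'(a)=\int_{E_{pq}}\lambda(\iota(x)a)\,dx$.

Write $y_{ij}$ for the coordinate on $E_{q_ip_j}$ in \eqref{eq:lambda}.
Integrating over the $y_{ij}$ with $j\geq i+2$ turns $\lambda^0$ into a
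$(V_1,\psi_f)$-equivariant functional, in the notation of \eqref{eq:shift}
with $\cV'=\bigoplus p_i$. The remaining integral is over $Y_0$. We have
$\iota(x)\in X_0$, and its commutator pairing with $Y_0$ is
$\psi(\pm\tr xy_{23})$. By Fourier inversion, $\lambda'(a)$ is the integral
of $\lambda^0(ya)$ over the subgroup $y_{23}=0$ of $\cY$.

Let $y$ lie in this subgroup, and let $1+z\in E_{p_3q_2}$. The matrix
$y(1+z)y^{-1}-1$ has the blocks
\[
 z,\quad y_{13}z,\quad-zy_{24},\quad-y_{13}zy_{24}
 \qquad\text{in positions}\qquad p_3q_2,\quad q_1q_2,\quad p_3p_4,\quad q_1p_4.
\]
The last block is absorbed by a translation of $y_{14}$. The other three
multiply $\lambda^0$ by $\psi(\tr z(y_{13}-y_{24}))$. Integration over $z$
therefore imposes $y_{13}=y_{24}$, which is the equation of
$\iota(E_{q\bar p})$. The rest of $Y$ is $E_{p_3p_2}E_{q_3p_2}E_{q_3q_2}$.
Together with $y_{12},y_{14},y_{34}$ and $y_{13}=y_{24}$, it gives
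coordinates on $\mathcal G$. Hence the left side is also a Haar integral
over $\mathcal G$.
\end{proof}

\begin{proposition}\label{prop:mult}
If $\pi=\pi_1\times\pi_2$ and $\Re s\gg0$, then
\[
 J_\pi(s)=C\,\bigl(J_{\pi_1}(s)\star J_{\pi_2}(s)\bigr)\circ
 \bigl(1\times M(\pi_2\nu^s,\pi_1^*\nu^{-s})\times1\bigr),
\]
where $C\ne0$ does not depend on $\pi_1$, $\pi_2$ or $s$.
\end{proposition}
\begin{proof}
View $f$ as induced from the four blocks. Let $\tilde f$ be the scalar
function obtained by pairing each $\pi_i$ with $\pi_i^*$. Let $N_0$ and
$N_0'$ be the unipotent radicals for the orders $(p,q,\bar p,\bar q)$ and
$(p,\bar p,q,\bar q)$. Let $L=G_{m_1}\times G_{m_2}$, embedded diagonally.

The pairing on $\pi\otimes\pi^*$ is an integral over a flag variety of
$G_m$. Inserting it in \eqref{eq:J} gives
\[
 J_\pi(s;f,a)=\int_{LN_0\backslash G_{2m}}\tilde f(g)
 \int_{E_{pq}}\mu(\iota(xg)a)\,dx\,dg.
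\]
The form $J_{\pi_1}\star J_{\pi_2}$ is integration against $\mu^0$ over
$LN_0'\backslash G_{2m}$. Its composite with the intertwining operator is
thus the integral of $\tilde f\mu^0$ over $L(N_0\cap N_0')\backslash G_{2m}$.
Since $N_0=(N_0\cap N_0')E_{q\bar p}$, this is
\[
 \int_{LN_0\backslash G_{2m}}\tilde f(g)
 \int_{E_{q\bar p}}\mu^0(\iota(yg)a)\,dy\,dg.
\]
For $\Re s\gg0$ the intertwining integral of $|\tilde f|$ converges. The
Iwasawa decomposition and \eqref{eq:gauge}, used for $m$, $m_1$ and $m_2$,
then show that all these integrals converge absolutely. Apply
Lemma~\ref{lem:fourier}.
\end{proof}

We shall use together with this the identity
\begin{equation}\label{eq:Lmult}
 \cL(s,\pi_1\times\pi_2)=\cL(s,\pi_1)\cL(s,\pi_2)
 \frac{L(2s,\pi_1\times\pi_2\omega)}{L(1+2s,\pi_1\times\pi_2\omega)}.
\end{equation}
Note also that if $\pi\subset\pi'$, the restriction of $J_{\pi'}$ to
$\pi\nu^s\times\pi'^*\nu^{-s}$ is the pullback of $J_\pi$.

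\begin{corollary}\label{cor:basic}
For irreducible $\pi$, the family $Z(s)$ extends meromorphically to $\C$ and
has no zeros. For generic $\pi$ and unramified normalized data,
$Z(s)=\cL(s,\pi)$.
\end{corollary}
\begin{proof}
Suppose that $\pi$ is supercuspidal or a character. Then $Z$ is a Mellin
transform in the central variable $t$. Its continuation follows from the
asymptotic expansion of $\lambda(d(t)a)$ at $t=0$. In the non-Archimedean
case this expansion comes from the Jacquet module of $A_m$, and in the
Archimedean case it is the expansion of a Whittaker function. Any
irreducible $\pi$ embeds in a product of such representations, so
Proposition~\ref{prop:mult} gives the continuation in general.

Averaging $a$ over $E_{23}$ multiplies $\lambda(d(h)a)$ by an arbitrary
function in $C_c^\infty(G_m)$. This excludes zeros if $F$ is
non-Archimedean, or if $\Re s\gg0$. If $F$ is Archimedean, multiplication by
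$|\det h|^2$ is given by a differential operator along $E_{23}$. A zero at
$s$ would therefore give zeros at $s+2,s+4,\dots$, which is impossible.

For $m=1$ the unramified formula is that of Jacquet--Shalika \cite{JS}.
Root exchange does not change values on spherical vectors. By
Proposition~\ref{prop:mult}, \eqref{eq:Lmult} and the Gindikin--Karpelevich
formula, $Z/\cL$ is constant for every $m$. The function $\lambda(d(h)a)$ is
supported on integral $h$, so the quotient tends to $1$ as
$\Re s\to\infty$.
\end{proof}

\section{Unfolding and the functional equation}\label{sec:unfold}
\subsection{A truncated Eisenstein series}
Let $\pi$ be a unitary cuspidal representation of $\GL_m(\A)$. The
coefficient $\lambda$ is nonzero on $\cE_m$. The constant term of $\cE_m$
of type $(2m,2m)$ vanishes for odd $m$. For $m=2n$ it has the form in
Theorem~\ref{thm:formula}, and maps onto $\cE_n\otimes\cE_n$ (see
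\cite{MW2,JL}). Define global $Z$ and $J_\pi$ by the adelic versions of
\eqref{eq:Z} and \eqref{eq:J}. They are Euler products, and they are
meromorphic by Corollary~\ref{cor:basic}. Write
$M(s)=M(\pi\nu^s,\pi^*\nu^{-s})$.

\begin{proposition}\label{prop:unfold}
One has $J_{\pi^*}(-s)\circ M(s)=J_\pi(s)$. Suppose that $m=2n$,
$\pi\simeq\pi^*$ and $\omega_\pi\omega^n=1$. Then $Z$ has at most a simple
pole at $s=0$, and
\[
 \Res_{s=0}Z(s;\varphi\otimes\varphi',\phi)
 =-\frac1n\sum_i\cP(\varphi,\phi_i)\cP(\varphi',\phi'_i).
\]
\end{proposition}
\begin{proof}
If $m$ is even, we may twist $\pi$ by an imaginary power of $\nu$ so that
$\omega_\pi\omega^{m/2}$ is either trivial or nontrivial on the ideles of
norm one.

\emph{Step 1: the constant term.}
Let $\phi\in\cE_m$, and let $\phi_\xi$ be its $(V,\psi_\xi)$-coefficient.
The global form of \eqref{eq:first} (see \cite[Lemma~7.1]{GRS}) and Fourier
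expansion along $E_{23}$ give
\begin{equation}\label{eq:constant}
 \int_{[N]}\phi^\psi(xg)\,dx=\sum_{\xi\in\Mat_m(\kk)}
 \int_{Y(\A)}\phi_\xi(y\iota(g))\,dy.
\end{equation}
Smoothness of $\phi$ along $E_{13}$ and $E_{23}$ gives rapid decay in $y$
and in $\xi$. As $\phi$ has uniform moderate growth, the right side
converges absolutely, with a majorant of moderate growth.

Suppose that $\xi$ is standard of rank $j$, with $0<j<m$. By
Lemma~\ref{lem:separate}, $\phi_\xi$ is left invariant under $N_{m-j,j}$ at
every finite place. It is also invariant under the rational points, and
hence under $N_{m-j,j}(\A)$. This group normalizes $Y$. So the terms of rank
$j$ are orthogonal to cusp forms on $M$.

The term $\xi=1$ is $\mu(\iota(g)\phi)$. The term $\xi=0$ vanishes for odd
$m$. For even $m$ its restriction to $M(\A)$ is $\Delta_P^{1/2}$ times the
$Y(\A)$-integral of $\sum_i\phi_i^\psi\otimes\phi_i'^\psi$, where the
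integral is taken over the translates of $\phi$.

\emph{Step 2: truncation.}
Let $f$ be a $K$-finite section, and let $H(g)$ be the value of
$\log|\det g_1/\det g_2|$ on the $M$-part of $g$. For $T$ and $\Re s$ large,
Arthur's truncation of the Eisenstein series is
\[
 \Lambda^T\Eis(g,f,s)=\sum_{\gamma\in P(\kk)\backslash\GL_{2m}(\kk)}
 \bigl(f_s\mathbf 1_{H\le T}-(M(s)f)_{-s}\mathbf 1_{H>T}\bigr)(\gamma g).
\]
It is rapidly decreasing and meromorphic in $s$ (see \cite{Ar}). We
integrate it against $\phi^\psi$ and unfold. For $\Re s\gg0$ this is
justified by the rapid decay of cusp forms on $M$.

Insert \eqref{eq:constant}. The invertible $\xi$ form one orbit with
stabilizer the diagonal $\GL_m$, and they give $J_\pi$ restricted to
$H\leq T$. The complementary part $J^{>T}$ is entire by the adelic version
of \eqref{eq:gauge}. In the term $\xi=0$, the integral over the center of
the first factor is
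\[
 \int_{m\log|z|\le T}|z|^{ms}\,d^\times z=\frac{e^{sT}}{ms}.
\]
Let $B(f)$ be obtained from $\sum_i\cP(\cdot,\phi_i)\cP(\cdot,\phi'_i)$ by
integration over $Y(\A)$ and $K$, as in \eqref{eq:J}. Put $B=0$ if $m$ is
odd or $\omega_\pi\omega^{m/2}\neq1$. We find
\begin{equation}\label{eq:MS}
 \int_{[\PGL_{2m}]}\Lambda^T\Eis(g,f,s)\phi^\psi(g)\,dg
 =J_\pi(s;f,\phi)+D(s;f)+D(-s;M(s)f),
\end{equation}
where $D(s;f)=e^{sT}B(f)/(ms)-J^{>T}(s;f,\phi)$.

\emph{Step 3: the conclusion.}
The substitution $(s,f)\mapsto(-s,M(s)f)$ preserves the left side of
\eqref{eq:MS} and the sum of the last two terms. This gives the functional
equation. If $\pi\simeq\pi^*$, then $M(0)=-1$ (see
\cite[Proposition~6.3]{KS}), and the left side is holomorphic at $0$. Hence
$J_\pi$ has at most a simple pole there, with residue $-2B(f)/m$. The
injectivity of Frobenius reciprocity and of root exchange gives the formula
for $Z$.
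\end{proof}

\subsection{The local functional equation}
Return to a place $v$ of $\kk$, and put
\[
 \Gamma(s,\pi)=\gamma(\tfrac12+s,\pi\times\wedge^2\sigma,\psi)\,
 \frac{\gamma(1+2s,\pi,\wedge^2\otimes\omega,\psi)}
 {\gamma(2s,\pi,\Sym^2\otimes\omega,\psi)}.
\]

\begin{proposition}\label{prop:FE}
There is a sign $\kappa_v$ such that, for every $m$ and every irreducible
representation $\pi$ of $G_m$,
\[
 J_{\pi^*}(-s)\circ M(s)=\kappa_v^m\,\Gamma(s,\pi)J_\pi(s).
\]
\end{proposition}
\begin{proof}
Consider first a global cuspidal $\pi$. By Proposition~\ref{prop:unfold},
the equation holds at each place with some meromorphic function
$u_v(s,\pi_v)$ in place of $\kappa_v^m$. Corollary~\ref{cor:basic} gives
$u_v=1$ for unramified data. The functional equations in
Section~\ref{sec:facts} give
\begin{equation}\label{eq:product}
 \prod_vu_v(s,\pi_v)=1.
\end{equation}

\emph{Step 1: characters at Archimedean places.}
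For a character $\chi$ and a Schwartz function $\Theta$ on $F^2$, set
\[
 f_\Theta(g)=\chi\nu^{s+1/2}(\det g)\int_{F^\times}\Theta((0,t)g)\,
 \chi^2\omega\nu^{2s+1}(t)\,d^\times t.
\]
Then $J_\chi(s;f_\Theta,\cdot)$ is the Jacquet--Shalika integral for
$\sigma$ at $s+\frac12$, twisted by $\chi$. By \cite{JLST}, the dual
integral equals this one times
$\gamma(\frac12+s,\chi\otimes\wedge^2\sigma,\psi)$.

Put $\Theta'(x,y)=\widehat\Theta(-y,x)$, and form $f_{\Theta'}$ with
$\chi^*$ and $-s$. On $G_2$, transpose-inverse is an inner automorphism
followed by division by the determinant. This turns the dual integral into
$\omega\chi(-1)J_{\chi^*}(-s;f_{\Theta'},\cdot)$. Tate's functional equation
gives
$f_{\Theta'}=\omega\chi(-1)\gamma(2s,\chi^2\omega,\psi)M(s)f_\Theta$.
The assertion follows. The opposite convention for the Fourier transform
changes only a factor $\omega(-1)$, which does not depend on $\chi$.

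\emph{Step 2: characters at finite places.}
Let $S$ be a finite set of finite places that contains those where $\sigma$
or $\psi$ ramifies. The group $\prod_{v\in S}\kk_v^\times$ injects into the
idele class group modulo the units at the finite places outside $S$. Hence
the unitary Hecke characters unramified outside $S$ have dense image in its
dual. Each $u_v$ is meromorphic along unramified twists. By Step 1 and
\eqref{eq:product}, the product $\prod_{v\in S}u_v(s,\chi_v)$ is therefore
constant when the $\chi_v$ vary independently. So each $u_v$ is a constant
$\kappa_v$.

By (M1), $\Gamma(s,\chi)\Gamma(-s,\chi^*)=M(-s)M(s)$. Applying the equation
twice gives $\kappa_v^2=1$. Also $\prod_v\kappa_v=1$.

\emph{Step 3: products.}
For $\pi=\pi_1\times\pi_2$, factor $M(s)$ according to
\[
 (\pi_1,\pi_2,\pi_1^*,\pi_2^*)\to(\pi_1,\pi_1^*,\pi_2,\pi_2^*)
 \to(\pi_1^*,\pi_1,\pi_2^*,\pi_2)\to(\pi_1^*,\pi_2^*,\pi_1,\pi_2).
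\]
Apply Proposition~\ref{prop:mult} to $\pi$ and $\pi^*$. By (M1), the last
arrow followed by the operator in $J_{\pi^*}$ is the scalar
\[
 \frac{\gamma(1+2s,\pi_1\times\pi_2\omega,\psi)}{\gamma(2s,\pi_1\times\pi_2\omega,\psi)}
 =\frac{\Gamma(s,\pi)}{\Gamma(s,\pi_1)\Gamma(s,\pi_2)}.
\]
So the equation passes to products, and then to their subrepresentations.
This settles all Archimedean and all unramified $\pi$.

\emph{Step 4: supercuspidal representations.}
Up to an unramified twist, a supercuspidal representation is a component of
a cuspidal representation of $\GL_m(\A)$ that is unramified at all other
finite places (see \cite[Appendice~1]{He1}). Its equation follows from
Step 3 and \eqref{eq:product}. A second use of Step 3 gives the general
case.
\end{proof}

\section{Poles and root numbers}\label{sec:poles}
\subsection{The right half-plane}
The discrete series of $\GL_2(\R)$ need a substitute for
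Proposition~\ref{prop:sequence}. Let $P'=M'N'$ be the parabolic subgroup of
type $(4,4)$ in $G_8$, and put $z_t=\diag(t1_4,1_4)$.

\begin{lemma}\label{lem:real}
Let $F=\R$. Let $\ell\ne0$ be an $N'$-invariant functional on $A_2$ that is
a generalized eigenvector for the $z_t$, with a character of exponent at
most $6$. Then $\ell\circ z_t=\omega(t)|t|^6\ell$.
\end{lemma}
\begin{proof}
We first show, as in Langlands' lemma, that
$\omega(t)^{-1}|t|^{-6}\langle z_ta,\tilde a\rangle$ has a limit as $t\to0$
for smooth vectors $a$ and $\tilde a$. We may work in
$\sigma\nu^{1/2}\times\sigma\nu^{-1/2}$ and replace $z_t$ by its conjugate
$\diag(1_4,t1_4)$. The expression is then
\[
 \int_{\Mat_4}\langle f(\bar n(x)),\tilde f(\bar n(tx))\rangle\,dx,
 \qquad\bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
Let $x_1\geq\dots\geq x_4$ be the singular values of $x$. Put
$r_i=(1+x_i^2)^{1/2}$ and $r_i'=(1+t^2x_i^2)^{1/2}$. For $|t|\le1$, the
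Iwasawa decomposition and the usual bound for matrix coefficients of
$\sigma$ show that the integrand is
\[
 \ll\prod_ir_i^{-5}r_i'^{-3}(r_i/r_i')^{2e_i+2i-5+\epsilon}
 \leq\prod_ir_i^{2e_i+2i-10+\epsilon}.
\]
The Jacobian is at most a constant times $\prod r_i^{8-2i}$, and
$e_i<\frac12$. Dominated convergence gives the limit.

Now smooth $\ell$ by a product of test functions on $N'$, $M'$ and the
opposite radical. The result is a smooth vector $\tilde a$ with
$\langle z_ta,\tilde a\rangle=\ell(z_ta_t)$. As $t\to0$, the vector $a_t$
tends to an average $a_0$ of $a$ over $M'$, which can be taken arbitrarily
close to $a$. Write $\ell\circ z_t=\chi(t)\sum_{i\le r}(\log|t|)^i\ell_i$
with $\ell_r\ne0$, and arrange that $\ell_r(a_0)\neq0$. Then
$\chi\omega^{-1}\nu^{-6}(t)(\log|t|)^r$ has a finite limit. Since $\chi$ has
exponent at most $6$, we get $\chi=\omega\nu^6$ and $r=0$.
\end{proof}

\begin{lemma}\label{lem:poles}
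Let $\delta$ be a unitary square-integrable representation of $G_m$. Then
$J_\delta$ is holomorphic for $\Re s>0$ and has at most a simple pole at
$s=0$. If there is a pole, then $m$ is even and $\delta\simeq\delta^*$. For
non-Archimedean $F$, there is a pole if and only if $\Per(\delta)\ne0$.
\end{lemma}
\begin{proof}
For $m=1$, the integral $Z$ converges on $\Re s>\eta-\frac12$ by
\eqref{eq:Whit}.

\emph{The non-Archimedean case.}
On the piece of rank $m$, the function $\lambda(d(h)a)$ runs through
$C_c^\infty(G_m)$. So on the image of the first map in
Proposition~\ref{prop:sequence}, the family $J_\delta$ is entire and
nowhere zero. Suppose that it has a pole of order $r$ at $s_0$, with
$\Re s_0\geq0$. Put $R=\C[\epsilon]/(\epsilon^r)$. Then
$\epsilon^rJ_\delta(s_0+\epsilon)$ is a surjection
\[
 \Phi(\delta\nu^{s_0+\epsilon}\times\delta^*\nu^{-s_0-\epsilon})\longrightarrow R
\]
that kills this image. By Proposition~\ref{prop:sequence}, we have
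$\epsilon R=0$ and $\Phi(\delta\nu^{s_0})\ne0$. Thus $r=1$ and $\Re s_0=0$,
and Lemma~\ref{lem:discrete} applies.

Conversely, suppose $\Phi(\delta)\ne0$. The last term of the sequence gives
a nonzero period on $\delta\times\delta^*$ that kills the image of the first
map. If $J_\delta$ were holomorphic at $0$, its value would be a second,
independent period. This contradicts Proposition~\ref{prop:standard}.

\emph{The case $F=\R$ and $m=2$.}
Let $h=\diag(t_1,t_2)$ with $|t_1|\le|t_2|$. Formula \eqref{eq:lambda} with
$m_1=m_2=1$ gives
\[
 \lambda(d(h)a)=|t_1|^{-1}|t_2|^5\int_\cY\lambda^0(d(h)ya)\,dy.
\]
By \eqref{eq:Whit}, $\lambda^0\circ d(h)$ is bounded by
$|t_1/t_2|^3|t_1t_2|^{2-\eta}(1+|t_2|)^{-N}$ times a fixed seminorm. Its
character has the entries $1,t_2,1$ along $q_1,\dots,q_4$. Apply
Lemma~\ref{lem:decay} to the rows $q_1,q_2,q_3$. For some $C$ and all $N$,
we obtain
\[
 |\lambda(d(h)a)|\ll|t_1|^{4-\eta}|t_2|^{-C}(1+|t_2|)^{-N},
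\]
uniformly for $a$ in bounded sets. The matrix coefficients of $\delta$ are
$O(|t_1/t_2|^{1/2})$, and the Haar density is $O(|t_2/t_1|)$. So $|t_1|$
occurs in $Z$ with exponent at least $\Re s+\frac12-\eta$.

It follows that $Z$ converges for $\Re s>\eta-\frac12$ once its integrand
is multiplied by a homogeneous polynomial in $h$ of large degree $b$. The
Lie algebra $\mathfrak n'$ of $N'$ acts on the integrand through linear
functions of $h$. Hence each polar coefficient of $Z$ at a point $s_0$ with
$\Re s_0\geq0$ vanishes on $\mathfrak n'^{\,b}A_2$. Moreover
\[
 Z(s;\cdot,z_ta)=\omega_\delta(t)^{-1}|t|^{6-2s}Z(s;\cdot,a),
\]
so the polar coefficients are generalized eigenvectors of exponent at most
$6$. They are $N'$-invariant. Otherwise, composing with elements of
$\mathfrak n'$ would give a nonzero invariant functional of exponent at most
$5$, against Lemma~\ref{lem:real}.

The same lemma now gives $\omega_\delta\nu^{2s_0}=\omega^{-1}$. Thus
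$\Re s_0=0$ and $\delta\nu^{s_0}\simeq(\delta\nu^{s_0})^*$. It also shows
that all polar coefficients are eigenvectors. For a pole of order at least
two, the second coefficient would not be one. So the pole is simple.
\end{proof}

\subsection{The sign of the functional equation}
\begin{lemma}\label{lem:orth}
Suppose that $m$ is even and that the parameter $\rho$ of $\delta$ is
orthogonal with similitude character $\omega^{-1}$. Then
$\varepsilon(\frac12,\delta\times\wedge^2\sigma,\psi)=\omega_\delta(-1)$.
\end{lemma}
\begin{proof}
The parameters of $\delta$ and $\sigma$ together take values in
\[
 \mathcal H=\{(g,h)\in\operatorname{GO}_m(\C)\times\GL_4(\C):
 \operatorname{sim}(g)\det h=1\}.
\]
Consider the orthogonal representation
$\mathcal W=(g\otimes\wedge^2h)\oplus g\oplus g^\vee$ of this group. Its
determinant is trivial. Let $\mathcal H'$ be the subgroup where $h$ is
diagonal. On it $\mathcal W=\mathcal W_0\oplus\mathcal W_0^\vee$, with
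\[
 \mathcal W_0=g\otimes(h_1h_2\oplus h_1h_3\oplus h_1h_4\oplus1).
\]
The determinant of $\mathcal W_0$ is a square because $m$ is even. So
$\mathcal W|_{\mathcal H'}$ lifts to the spin group. The space
$\mathcal H/\mathcal H'$ is connected and simply connected. Hence
restriction is injective on $H^2(B\mathcal H,\mathbb Z/2)$, and $\mathcal W$
lifts as well.

By Deligne's theorem \cite{De}, an orthogonal parameter of trivial
determinant that lifts to the spin group has root number $1$. Monodromy
does not affect this: the multiplicity spaces of the even-dimensional
representations of $\operatorname{SL}_2$ are symplectic, and the others
contribute even powers of signs. Finally, $\rho\oplus\rho^\vee$ has root
number $\omega_\delta(-1)$.
\end{proof}

\begin{proposition}\label{prop:sign}
For unitary square-integrable $\delta$, the family $J_\delta$ has a pole at
$s=0$ if and only if $\delta$ is positive.
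\end{proposition}
\begin{proof}
By Lemma~\ref{lem:poles}, we may assume that $m$ is even and
$\delta\simeq\delta^*$. By that lemma and Corollary~\ref{cor:basic}, the
leading term of $J_\delta$ is $s^{-r}J_0$ with $r\in\{0,1\}$. Put $o=1$ if
$\delta$ is symplectic, and $o=0$ otherwise.

Identify $\delta^*$ with $\delta$. In the Whittaker model, the pairing is a
multiple of $\int W(p)W'(\epsilon p)\omega(\det p)\,dp$. The integral is over
the mirabolic subgroup modulo its maximal unipotent subgroup, and
$\epsilon=\diag(\dots,-1,1)$ (see \cite{Ber,Bar}). Interchanging $W$ and
$W'$ multiplies it by $\omega(-1)^{m/2}$. Hence
$J_{\delta^*}=\omega(-1)^{m/2}J_\delta$.

Let $\rho$ be the parameter of $\delta$, and put
$\rho'=\wedge^2\rho\otimes\omega$. Multiply the equation of
Proposition~\ref{prop:FE} by $\gamma(2s,\delta\times\delta^\vee,\psi)$, and
compare leading terms using (M3). This gives
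\[
 \omega(-1)^{m/2}(-1)^r=\varepsilon(\tfrac12,\delta\times\wedge^2\sigma,\psi)
 \lim_{s\to0}\gamma(2s,\rho',\psi)\gamma(1+2s,\rho',\psi).
\]
As $\rho'$ is self-dual,
$\gamma(1+2s,\rho',\psi)=\det\rho'(-1)/\gamma(-2s,\rho',\psi)$. The function
$\gamma(s,\rho',\psi)$ vanishes to order $o$ at $0$, and
$\det\rho'(-1)=\omega_\delta(-1)\omega(-1)^{m/2}$. Therefore
\[
 (-1)^r=(-1)^o\,\omega_\delta(-1)\,
 \varepsilon(\tfrac12,\delta\times\wedge^2\sigma,\psi).
\]
For $o=1$ this is the assertion. For $o=0$, Lemma~\ref{lem:orth} gives $r=0$.
\end{proof}

\begin{proposition}\label{prop:normalized}
Let $\pi=\delta_1\times\dots\times\delta_r$ be irreducible and generic, with
exponents in $(-\frac12,\frac12)$. Then $Z(s)/\cL(s,\pi)$ is holomorphic at
$s=0$. Its value is nonzero if and only if every symplectic $\delta_i$ is
positive.
\end{proposition}
\begin{proof}
We may replace $Z$ by $J_\pi$. By Proposition~\ref{prop:mult},
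\eqref{eq:Lmult} and (M2), the order of $J_\pi/\cL$ at $0$ is the sum of the
orders for the $\delta_i$. So let $\pi=\delta\nu^e$, with $\delta$ unitary.

If $e>0$, both $J_\pi$ and $\cL$ are holomorphic and nonzero at $0$. If
$e=0$, then by \eqref{eq:exp} the function $\cL$ has a simple pole when
$\delta$ is symplectic, and is holomorphic and nonzero otherwise. We conclude
by Proposition~\ref{prop:sign}.

Let $e<0$. Up to $\varepsilon$-factors,
\[
 \Gamma(s,\pi)=\frac{\cL(-s,\pi^*)}{\cL(s,\pi)}\,
 \frac{L(2s,\pi\times\pi\omega)}{L(1+2s,\pi\times\pi\omega)}.
\]
Proposition~\ref{prop:FE} and (M2) show that the order for $\pi$ equals the
order for $\pi^*$. The latter is zero by the case $e>0$.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
Part (1) was proved in Section~\ref{sec:unique}. By Lemma~\ref{lem:poles}
and Proposition~\ref{prop:sign}, an essentially square-integrable
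representation has a period exactly when it is positive. So the condition in
(2) is necessary by Proposition~\ref{prop:standard}. Conversely, the leading
term of $J_\delta$ at $0$ is a nonzero period on $\delta\times\delta^*$. As
$\pi$ is irreducible, we may make the paired factors adjacent. The operation
$\star$ then gives a nonzero period on $\pi$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:global} and~\ref{thm:formula}]
The local assertions of Theorem~\ref{thm:formula} are
Corollary~\ref{cor:basic} and Proposition~\ref{prop:normalized}.

If $\cP\ne0$, Proposition~\ref{prop:standard} gives $\pi_v\simeq\pi_v^*$ at
all finite places. Then $\pi\simeq\pi^*$ by strong multiplicity one.
Condition (1) also implies $\pi\simeq\pi^*$, so we may assume this. For
factorizable data,
\[
 Z(s)=\frac{L(\frac12+s,\pi\times\wedge^2\sigma)\,L(2s,\pi,\wedge^2\otimes\omega)}
 {L(1+2s,\pi,\Sym^2\otimes\omega)}\prod_v\frac{Z_v(s)}{\cL(s,\pi_v)}.
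\]
The product is finite and holomorphic at $0$.

If (1) fails, the functional equation shows that
$L(s,\pi,\wedge^2\otimes\omega)$ is holomorphic at $0$. Then $Z$ has no
residue there. If (1) holds, this $L$-function has a simple pole at $0$, and
$L(1,\pi,\Sym^2\otimes\omega)$ is finite and nonzero.
Proposition~\ref{prop:unfold} now gives the formula of
Theorem~\ref{thm:formula}.

The constant term maps $\cE_{2n}$ onto $\cE_n\otimes\cE_n$. Hence $\cP\ne0$
if and only if the residue of $Z$ at $0$ is not identically zero. By the
preceding paragraph and Proposition~\ref{prop:normalized}, this happens
exactly when (1), (2) and (3) hold.
\end{proof}

\begin{remark}
The global argument does not use uniqueness of periods at Archimedean
places, and we do not prove it. We also leave open whether
Theorem~\ref{thm:local}(1) holds for the unitary generic $\sigma$ that
violate \eqref{eq:exp}. These are not local components of cuspidal
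representations.
\end{remark}

\begin{thebibliography}{CFGK}
\bibitem[Ar]{Ar} J. Arthur, \emph{A trace formula for reductive groups II},
Compositio Math. 40 (1980).
\bibitem[Bar]{Bar} E. M. Baruch, \emph{A proof of Kirillov's conjecture},
Ann. of Math. 158 (2003).
\bibitem[Ber]{Ber} J. Bernstein, \emph{$P$-invariant distributions on
$\GL(N)$ and the classification of unitary representations of $\GL(N)$},
Lecture Notes in Math. 1041 (1984).
\bibitem[CFGK]{CFGK} Y. Cai, S. Friedberg, D. Gourevitch and E. Kaplan,
\emph{The generalized doubling method: $(k,c)$ models}, arXiv:2109.11309.
\bibitem[CG]{CG} A. Cauchi and A. Gutierrez Terradillos, \emph{On periods
and $L$-functions for $\GL_4\times\GL_2$}, arXiv:2602.14586.
\bibitem[CS]{CS} F. Chen and B. Sun, \emph{Uniqueness of twisted linear
periods and twisted Shalika periods}, Sci. China Math. 63 (2020).
\bibitem[De]{De} P. Deligne, \emph{Les constantes locales de l'\'equation
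fonctionnelle de la fonction $L$ d'Artin d'une repr\'esentation
orthogonale}, Invent. Math. 35 (1976).
\bibitem[FJ]{FJ} S. Friedberg and H. Jacquet, \emph{Linear periods},
J. Reine Angew. Math. 443 (1993).
\bibitem[GGP]{GGP} W. T. Gan, B. H. Gross and D. Prasad, \emph{Symplectic
local root numbers, central critical $L$-values, and restriction problems in
the representation theory of classical groups}, Ast\'erisque 346 (2012).
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent
map from automorphic representations of $\GL(n)$ to classical groups},
World Scientific, 2011.
\bibitem[He1]{He1} G. Henniart, \emph{La conjecture de Langlands locale pour
$\GL(3)$}, M\'em. Soc. Math. France 11--12 (1984).
\bibitem[He2]{He2} G. Henniart, \emph{Sur la fonctorialit\'e, pour $\GL(4)$,
donn\'ee par le carr\'e ext\'erieur}, Mosc. Math. J. 9 (2009).
\bibitem[JL]{JL} D. Jiang and B. Liu, \emph{On Fourier coefficients of
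automorphic forms of $\GL(n)$}, Int. Math. Res. Not. (2013).
\bibitem[JLR]{JLR} H. Jacquet, E. Lapid and J. Rogawski, \emph{Periods of
automorphic forms}, J. Amer. Math. Soc. 12 (1999).
\bibitem[JLST]{JLST} D. Jiang, D. Liu, B. Sun and F. Tian, \emph{Local
Jacquet--Shalika integrals and modifying factors}, arXiv:2609.05220.
\bibitem[JR]{JR} H. Jacquet and S. Rallis, \emph{Uniqueness of linear
periods}, Compositio Math. 102 (1996).
\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{Exterior square
$L$-functions}, in Automorphic forms, Shimura varieties, and $L$-functions
II, Academic Press, 1990.
\bibitem[Kim]{Kim} H. Kim, \emph{Functoriality for the exterior square of
$\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[KL]{KL} A. Kret and E. Lapid, \emph{Jacquet modules of ladder
representations}, C. R. Math. Acad. Sci. Paris 350 (2012).
\bibitem[KM]{KM} E. Kaplan and J. M\"ollers, \emph{A Godement--Jacquet type
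integral and the metaplectic Shalika model}, arXiv:1603.01671.
\bibitem[KS]{KS} C. D. Keys and F. Shahidi, \emph{Artin $L$-functions and
normalization of intertwining operators}, Ann. Sci. \'Ecole Norm. Sup. 21
(1988).
\bibitem[LLX]{LLX} Y. Li, H. Lu and J. Xiao, \emph{Uniqueness of twisted
linear periods}, arXiv:2610.26983.
\bibitem[Mat]{Mat} N. Matringe, \emph{Distinguished generic representations
of $\GL(n)$ over $p$-adic fields}, Int. Math. Res. Not. (2011).
\bibitem[MOY]{MOY} N. Matringe, O. Offen and C. Yang, \emph{Intertwining
periods, $L$-functions and local-global principles for distinction of
automorphic representations}, arXiv:2509.00441.
\bibitem[MW1]{MW1} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de
Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196
(1987).
\bibitem[MW2]{MW2} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre
r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
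\bibitem[Pr]{Pr} D. Prasad, \emph{The space of degenerate Whittaker models
for $\GL(4)$ over $p$-adic fields}, in Cohomology of arithmetic groups,
$L$-functions and automorphic forms, Tata Institute, 2001.
\bibitem[Sh1]{Sh1} F. Shahidi, \emph{Fourier transforms of intertwining
operators and Plancherel measures for $\GL(n)$}, Amer. J. Math. 106 (1984).
\bibitem[Sh2]{Sh2} F. Shahidi, \emph{Local coefficients as Artin factors for
real groups}, Duke Math. J. 52 (1985).
\bibitem[Sh3]{Sh3} F. Shahidi, \emph{A proof of Langlands' conjecture on
Plancherel measures; complementary series for $p$-adic groups}, Ann. of
Math. 132 (1990).
\bibitem[Sh4]{Sh4} F. Shahidi, \emph{On non-vanishing of twisted symmetric
and exterior square $L$-functions for $\GL(n)$}, Pacific J. Math. 181 (1997).
\bibitem[She]{She} D. She, \emph{Local Langlands correspondence for the
twisted exterior and symmetric square $\epsilon$-factors of $\GL_n$},
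arXiv:1910.02525.
\bibitem[Var]{Var} S. Varma, \emph{On a result of Moeglin and Waldspurger in
residual characteristic $2$}, Math. Z. 277 (2014).
\bibitem[Wal]{Wal} N. Wallach, \emph{Real reductive groups II}, Academic
Press, 1992.
\end{thebibliography}

\end{document}
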